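\documentclass{llncs}

\usepackage[left=1.3in,right=1.3in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\cmso}{C$_2$MSO}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\out}{\mathrm{Out}}

\begin{document}

\title{An Optimal Logical Grid Theorem for Graphs of Large Rank-width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}

Every property expressible in monadic second-order logic with parity (\cmso)
can be decided in polynomial time on graphs of bounded rank-width. In the
opposite direction, Courcelle and Oum proved that this logic defines large
grids in graphs of sufficiently large rank-width. However, their proof passes
through the grid theorem for binary matroids, and the grids it guarantees are
much too small to locate the point where model checking becomes hard.

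In this paper we determine the correct size. We show that one fixed formula,
using a fixed number of vertex colors, defines addition on $\Omega(r)$ vertices
of every graph of rank-width $r$, and therefore also a grid of side
$\Omega(\sqrt r)$. Both bounds are optimal, and the proof does not use any
excluded grid theorem. It follows that, if the linear-time hierarchy requires
exponential circuits, then \cmso\ model checking on the colorings of a graph
class can take polynomial time only if the class has rank-width $O(\log n)$.
This threshold is also optimal.

\end{abstract}

\section{Introduction}

Two basic algorithmic meta-theorems state that properties expressible in
monadic second-order (MSO) logic can be decided efficiently on graphs of
bounded treewidth \cite{Courcelle90} and, if only vertex sets are quantified,
on graphs of bounded cliquewidth or, equivalently, bounded rank-width
\cite{CMR00,OumS06}. Both remain true if the vertices are colored and the logic
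can test the parity of a set. It is natural to ask whether the width really has
to be bounded, or whether it could be allowed to grow with the number $n$ of
vertices.

For treewidth a good deal is known. The usual way to prove hardness is to define
a grid inside the graph and use it to simulate a computation. What matters is
the size of this grid, since it limits the size of the instances that a
reduction can encode. Using the grid-like minors of Reed and Wood
\cite{ReedW12}, whose order is polynomial in the treewidth, Kreutzer and Tazari
\cite{Kreutzer12,KreutzerT10} proved conditional hardness for classes which are
closed under colorings or subgraphs and whose treewidth exceeds roughly
$\log^{28}n$ sufficiently often. Ganian et al.\ \cite{GanianHLORS14} proved a
related result for vertex set quantification on subgraph-closed classes of
colored graphs, under non-uniform assumptions. Polynomial bounds have since
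been obtained for grid minors as well \cite{ChekuriC16,ChuzhoyT21}.

These arguments select edges, either by coloring them or by deleting them, and
so they do not apply to dense graphs in general. Kreutzer \cite[Section
9]{Kreutzer12} raised the problem of finding a dense counterpart, and observed
that what is missing is a replacement for grid-like minors. A qualitative
replacement exists: Courcelle and Oum \cite{CourcelleO07} showed that MSO logic
with parity, denoted \cmso, defines arbitrarily large grids in every class of
unbounded rank-width. Their proof uses the grid theorem for representable
matroids \cite{GeelenGW07}, and one can now also use the grid theorem for
vertex-minors \cite{GeelenKMW23}. Neither of these proofs gives a polynomial
bound.

The main result of this paper settles the quantitative form of the theorem of
Courcelle and Oum, up to a constant factor. Specifically, we show that

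\begin{itemize}

\item A fixed \cmso\ formula with set parameters defines addition on
$\Omega(r)$ vertices of every graph of rank-width $r$. Another one defines
every grid with at most $cr$ vertices, for a constant $c>0$. No formula can do
better by more than a constant factor.

\item If some language of the linear-time hierarchy needs circuits of size
$2^{\Omega(m)}$ for all large input lengths $m$, then every class on whose
colorings \cmso\ model checking takes polynomial time has rank-width $O(\log
n)$. Under the corresponding form of the exponential time hypothesis the bound
is $O(\log n\log\log n)$. The class does not need to be closed under any graph
operation, nor to be constructible.

\item There is a class of rank-width $\Theta(\log n)$ on whose colorings \cmso\
model checking takes polynomial time.

\end{itemize}

Our technique is to group together vertices whose neighborhoods are almost the
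same. Vertices with the same neighborhood form the types used by Lampis
\cite{Lampis09}, and vertices whose neighborhoods differ in few places are the
near-twins of Gajarsk\'y et al.\ \cite{GajarskyHOLR20}. We measure the
difference between two neighborhoods by its rank in a matroid which describes
the highly connected part of the graph. If there are few types up to error $d$,
we can order $\Omega(r)$ vertices along a path, except for ties of size
$O(d^2)$. If there are many, we can break ties of size polynomial in $d$ by
counting randomly colored neighbors. At the value of $d$ where one case turns
into the other both arguments are available, and together they give a linear
order.

\section{Definitions and Preliminaries}

\subsection{Logic and definability}

Graphs $G(V,E)$ are finite, simple and undirected. We write $N(v)$ for the
neighborhood of $v$ and $\oplus$ for symmetric difference, and we identify sets
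with their characteristic vectors over $GF(2)$. A coloring of $G$ is a tuple of
subsets of $V$. The formulas of \cmso\ are built from adjacency, equality,
membership and the predicate ``$|X|$ is even'', using Boolean connectives and
quantification over vertices and vertex sets.

We will say that a relation on vertices or vertex sets is \emph{definable} if
it is defined by a \cmso\ formula once suitable vertex sets, called parameters,
have been assigned to its remaining free variables. The parameters may depend
on anything, but \emph{the formula must not depend on the graph or on any of
the numbers in the statement}. When a lemma assumes that some relation is
definable, the formula in its conclusion depends only on the formula in its
assumption. A bounded number of alternative formulas can be merged into one, by
adding parameters whose emptiness selects the alternative.

A \emph{preorder} will always be a linear preorder, that is, a partition into
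classes together with a linear order of the classes. Two distinct elements of
the same class are \emph{tied}. We will often use the fact that if a set has a
definable linear order, then the lexicographic order of its subsets is
definable.

\subsection{Rank-width and a matroid on the vertices}

Let $A$ be the adjacency matrix of $G$ over $GF(2)$, and let $A[X,Y]$ be its
submatrix with rows $X$ and columns $Y$. The cut-rank of $Z\subseteq V$ is
$\rho(Z)=\rk\,A[Z,V\setminus Z]$. This function is symmetric and submodular
\cite{OumS06}. The rank-width of $G$ is the minimum, over all subcubic trees
with leaf set $V$, of the largest cut-rank of a bipartition of $V$ given by an
edge of the tree.

We will need only one fact about rank-width. Oum and Seymour \cite[Section
5]{OumS06} proved that a graph of rank-width $r$ has a \emph{well-linked} set
$W$ of size $r-1$, that is, a set such that
\begin{equation} \label{eq:wl}
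\rho(Z)\ge \min\{|W\cap Z|,|W\setminus Z|\} \quad\text{for all } Z\subseteq V.
\end{equation}
Until the end of Section~\ref{sec:many} we fix $G$ and $W$, assume that $r$ is
larger than a suitable constant, and set
$$ t=\lfloor |W|/3\rfloor, \qquad h=\lfloor t/20\rfloor. $$

\begin{definition}

A set $Z\subseteq V$ is \emph{small} if $\rho(Z)<t$ and $|Z\cap W|<t$. For
$U\subseteq V$, let $\kappa(U)$ be the minimum cut-rank of a small superset of
$U$, or $t$ if there is no such superset. Let $\cl(U)=\{v\ |\
\kappa(U\cup\{v\})=\kappa(U)\}$.

\end{definition}

This is the usual construction of the matroid of a tangle
\cite{RobertsonS91,GeelenGRW06}. We include a proof of the properties we need.

\begin{lemma} \label{lem:matroid}

The function $\kappa$ is the rank function of a matroid of rank $t$ on $V$, in
which all subsets of $W$ of size at most $t$ are independent. Furthermore, if
$\kappa(U)<t$, then $\kappa(U)\le\rho(U)$, the set $\cl(U)$ is small, and
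$\rho(\cl(U))=\kappa(U)$.

\end{lemma}

\begin{proof}

Suppose that $\rho(Z)<t$ and that $Z$ is contained in the union of two small
sets. Then $|W\setminus Z|>t$, so by (\ref{eq:wl}) we have $|Z\cap W|\le
\rho(Z)$ and $Z$ is small. In particular, every set $Z$ which is contained in
the union of two small sets satisfies $\kappa(Z)\le\rho(Z)$.

Clearly $\kappa$ is monotone, $\kappa(U)\le|U|$ and $\kappa(V)=t$. The
submodular inequality for $U,U'$ follows from monotonicity if $\kappa(U)=t$ or
$\kappa(U')=t$. Otherwise, let $Z,Z'$ be small supersets attaining the two
values. Then
$$ \kappa(U\cup U')+\kappa(U\cap U')\le \rho(Z\cup Z')+\rho(Z\cap Z')\le
\kappa(U)+\kappa(U'). $$
So $\kappa$ is a matroid rank function. The claim on subsets of $W$ holds
because $|Z\cap W|\le\rho(Z)$ for small $Z$.

Now let $\kappa(U)=k<t$. We have already seen that $k\le\rho(U)$. If $Z,Z'$ are
small supersets of $U$ of cut-rank $k$, then $\rho(Z\cap Z')\ge k$. Hence
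$\rho(Z\cup Z')\le k$, and $Z\cup Z'$ is again such a superset. The largest
such superset therefore consists exactly of the vertices $v$ with
$\kappa(U\cup\{v\})=k$. \qed

\end{proof}

From now on, the \emph{rank} of a vertex set and the word \emph{independent}
refer to this matroid, and never to the absence of edges. A \emph{coloop} of a
set $U$ is an element whose removal decreases the rank of $U$. The coloops of
$U$ form an independent set, and each of them is a coloop of every subset of
$U$ that contains it.

\begin{definition}

The \emph{distance} of two vertices is $\dist(u,v)=\kappa(N(u)\oplus N(v))$.

\end{definition}

This distance is at most $t$. It satisfies the triangle inequality, because
$\kappa$ is monotone and subadditive.

\section{Comparing sizes}

In this Section we show that \cmso\ can compare the sizes of independent sets.
The first lemma is a variant of Oum's linking theorem for cut-rank
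\cite{Oum05}. As in \cite{CourcelleO07}, the parity predicate is used to
express linear equations.

\begin{lemma} \label{lem:link}

If $X,Y$ are independent sets of the same size, then there is a definable
linear bijection from the subsets of $Y$ to the subsets of $X$.

\end{lemma}

\begin{proof}

We can use the identity on $X\cap Y$, so assume that $X$ and $Y$ are disjoint.
Let $m=|X|\le t$ and $R=V\setminus(X\cup Y)$. For every $R'\subseteq R$ we have
$\rho(X\cup R')\ge m$. Indeed, if this cut-rank is less than $t$, then by
(\ref{eq:wl}) one side of the cut is small, and that side contains $X$ or $Y$.

Let $a_v$ be the row of $v$ in $A[V,Y\cup R]$, and for $v\in R$ let $e_v$ be
the unit vector at $v$. Consider the sets $\{a_x\}$ for $x\in X$ and
$\{a_v,e_v\}$ for $v\in R$. Rado's theorem \cite{Rado42} states that a family
of sets of vectors has linearly independent representatives if any $k$ of the
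sets together span a space of dimension at least $k$. The sets indexed by
$X'\subseteq X$ and $R'\subseteq R$ span a space of dimension
$$ |R'|+\rk\,A[X'\cup R',Y\cup(R\setminus R')]\ \ge\ |R'|+\rho(X\cup
R')-|X\setminus X'|\ \ge\ |R'|+|X'|, $$
so such representatives exist. If $P$ is the set of $v\in R$ represented by
$a_v$, then $A[X\cup P,Y\cup P]$ is nonsingular. Take an inclusion-minimal
$P\subseteq R$ for which this matrix is nonsingular.

For $L\subseteq P$, let $A_L$ be obtained from $A$ by putting ones in the
diagonal entries indexed by $L$. The determinant of $A_L[P,P]$ is a multilinear
polynomial in the characteristic vector of $L$, and its monomial of top degree
has coefficient 1. So we can choose $L$ such that $A_L[P,P]$ is nonsingular. By
the minimality of $P$ we also have
$$ \det A_L[X\cup P,Y\cup P]=\sum_{L'\subseteq L}\det A[X\cup(P\setminus
L'),Y\cup(P\setminus L')]=1. $$
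It follows that the Schur complement $M=A[X,Y]+A[X,P]A_L[P,P]^{-1}A[P,Y]$ is
nonsingular. Finally, $MU=U'$ holds iff there is a set $Q\subseteq P$ with
$$ A[P,Y]U+A_L[P,P]Q=0 \quad\text{and}\quad A[X,Y]U+A[X,P]Q=U'. $$
Each row of these equations is a condition on the parity of $|N(v)\cap(U\cup
Q)|$ for one vertex $v$. Hence $M$ is definable with parameters $X,Y,P,L$. \qed

\end{proof}

\begin{lemma} \label{lem:eq}

There is a formula $eq(X,Y)$ which always implies $|X|=|Y|$, and which holds
whenever $X$ and $Y$ are independent and have the same size. Furthermore, the
relation $\kappa(U)\le\kappa(U')$ is definable, and so is the property
$\kappa(U)\le k$ for any given $k$.

\end{lemma}

\begin{proof}

Let $eq(X,Y)$ state that, for some choice of parameters, the formula of
Lemma~\ref{lem:link} defines a bijection between the subsets of $Y$ and those
of $X$. Both claimed properties are immediate.

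Fix $W'\subseteq W$ of size $t-1$. For $I\subseteq W'$, consider the following
statement: there are sets $Z\supseteq U$ and $B\subseteq Z$ such that the rows
of $B$ span all rows of $A[Z,V\setminus Z]$, and each of $B$ and $Z\cap W$ is
related by $eq$ to some subset of $I$. This is expressible in \cmso. If it
holds, then $Z$ is small and $\kappa(U)\le|I|$.

Conversely, suppose that $\kappa(U)\le|I|$. Take $Z=\cl(U)$ and let $B$ be a
row basis of $A[Z,V\setminus Z]$, so that $|B|=\kappa(U)$. Since
$\cl(B)\subseteq Z$, Lemma~\ref{lem:matroid} gives
$\kappa(B)=\rho(\cl(B))\ge|B|$, and $B$ is independent. The set $Z\cap W$ has
size at most $\rho(Z)\le|I|$ and is also independent. So the statement holds.

We can therefore define $\kappa(U)\le|I|$ for $I\subseteq W'$. Since $\kappa$
never exceeds $t$, both remaining claims follow. \qed

\end{proof}

Thus, it will be enough to define a linear order on $\Omega(t)$ independent
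vertices, because we can then define addition by comparing the sizes of
intervals.

\section{Graphs with few approximate types}

Suppose that there is no large independent set whose vertices are far from each
other. We will show that the graph then differs from a matrix of low rank by a
definable digraph whose out-neighborhoods have small rank. In this digraph we
find a long path, by adapting the argument of Gy\'arf\'as \cite{Gyarfas87}.

\begin{lemma} \label{lem:few}

Let $d\ge1$ be an integer, and suppose that there is no independent set of $h$
vertices with pairwise distances greater than $d$. Then some independent set of
size $h$ has a definable preorder whose classes have size at most $3d^2$.

\end{lemma}

\begin{proof}

If $2d^2\ge h$ we can use a single class, so assume that $2d^2<h$.

First, we construct the digraph. Let $X$ be a maximal independent set with
pairwise distances greater than $d$, so $|X|<h$. For $v\notin\cl(X)$ the list
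$L(v)=\{x\in X\ |\ \dist(v,x)\le d\}$ is nonempty. Call such a vertex $v$
\emph{heavy} if $|L(v)|\ge d$, and \emph{light} otherwise. Let $X^*$ be a
maximal set of heavy vertices with pairwise disjoint lists. Then $|X^*|\le
h/d$, and every heavy vertex is within distance $2d$ of a vertex of $X^*$.

Join two vertices of $X^*$ if their distance is at most $4d$, and take a
spanning tree of each component of the resulting graph. Let $F$ be the closure
of the union of $X$ and all the sets $N(x)\oplus N(x')$, where $xx'$ is a tree
edge. Then $\kappa(F)\le h+4d\cdot h/d=5h$, and vertices in the same component
have the same neighbors outside $F$.

The \emph{centers} of a light vertex are the members of its list. The centers
of a heavy vertex are the vertices of $X^*$ within distance $2d$ of it. For
$v\notin F$ let
$$ \Gamma(v)=\bigcup_{x\text{ a center of }v}(N(v)\oplus N(x))\setminus F. $$
We view $\Gamma(v)$ as the out-neighborhood of $v$ in a digraph on $V\setminus
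F$, which is definable by Lemma~\ref{lem:eq}. If $v$ is light then
$\kappa(\Gamma(v))\le d^2$. If $v$ is heavy then all its centers are in one
component, so all sets in the union are equal and $\kappa(\Gamma(v))\le2d$. In
both cases $\kappa(\Gamma(v))\le2d^2$. Observe also that, outside
$F\cup\Gamma(v)$, the row of $v$ in $A$ agrees with one of the at most $2h$
rows of $X\cup X^*$.

For $B\supseteq F$ and $v\notin F$, let $R_B(v)$ be the set of vertices,
including $v$, which can be reached from $v$ by a directed path that avoids $B$
after its first vertex. We claim that for all $T\subseteq V\setminus F$,
\begin{equation} \label{eq:reach}
\text{if } \kappa(B)\le7h \text{ and } \kappa(R_B(v))\le 9h \text{ for all }
v\in T, \text{ then } \kappa\Big(B\cup\bigcup_{v\in T}R_B(v)\Big)\le9h.
\end{equation}
To see this, start from $K=\cl(B)$ and add the sets $R_B(v)$ one at a time. Let
$U$ be the set obtained after some step. Every $u\in U\setminus K$ has
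$F\cup\Gamma(u)\subseteq U$, so these vertices have at most $2h$ different rows
in $A[U,V\setminus U]$. Hence $\rho(U)\le\rho(K)+2h\le9h$. If the previous set
had rank at most $9h$, then $\kappa(U)\le18h<t$, and Lemma~\ref{lem:matroid}
improves this to $\kappa(U)\le\rho(U)\le9h$. The claim follows by induction.

Next, we construct a path $p_1,p_2,\ldots$. Set $B_0=F$ and
$B_i=B_{i-1}\cup\{p_i\}\cup\Gamma(p_i)$. We maintain the invariant
$$ \kappa(B_{i-1})<6h \quad\text{and}\quad \kappa(R_{B_{i-1}}(p_i))>9h. $$
A suitable $p_1$ exists by (\ref{eq:reach}), applied with $B=F$ and
$T=V\setminus F$. Once $p_i$ has been chosen, we stop if $\kappa(B_i)\ge6h$.
Otherwise, let $T=B_i\setminus(B_{i-1}\cup\{p_i\})$, which is a subset of
$\Gamma(p_i)$. Consider a vertex $w\in R_{B_{i-1}}(p_i)\setminus B_i$ and a
path witnessing this. The second vertex of the path lies in $B_i$, so its last
vertex in $B_i$ is some $v\in T$, and $w\in R_{B_i}(v)$. By the invariant and
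(\ref{eq:reach}), some $v\in T$ must then have $\kappa(R_{B_i}(v))>9h$. We take
it as $p_{i+1}$.

Since $p_{i+1}\notin B_{i-1}\cup\{p_i\}$, the chosen vertices are distinct and
the process stops, say at $p_\ell$. For the same reason there is no arc from
$p_i$ to $p_j$ when $j\ge i+2$. Therefore, $i\le j$ holds iff every directed
path from $p_1$ to $p_j$ inside $\{p_1,\ldots,p_\ell\}$ contains $p_i$. This
shows that the order of the path is definable.

Finally, $\kappa(B_\ell\setminus F)\ge6h-5h$, so $B_\ell\setminus F$ contains
an independent set of size $h$. Preorder its vertices $z$ by the least $i$ with
$z\in\{p_i\}\cup\Gamma(p_i)$. Each class is an independent set of rank at most
$2d^2+1\le3d^2$. \qed

\end{proof}

\section{Graphs with many approximate types} \label{sec:many}

We now want to break ties using the fact that tied vertices are far apart. The
first difficulty is that the vertices which are far apart may not be the ones
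which Lemma~\ref{lem:few} has preordered. So, let us show that a preorder can
be moved to any other independent set, at the cost of a constant factor.

\begin{lemma} \label{lem:move}

Let $X,Z$ be independent sets of size $h$, and suppose that $Z$ has a definable
preorder with classes of size at most $s$. Then some $X'\subseteq X$ with
$|X'|\ge h/8$ has a definable preorder with classes of size less than $4s$.

\end{lemma}

\begin{proof}

We may assume that $h\ge4s$. Apply Lemma~\ref{lem:link}, and let $M_x\subseteq
Z$ be the image of $\{x\}$ for $x\in X$. These $h$ vectors are linearly
independent. Given a set $S\subseteq Z$, the \emph{signature} of $x$ is the
sequence of the parities of $|M_x\cap S\cap Q|$, where $Q$ runs through the
classes of $Z$ in order. Comparing signatures lexicographically gives a
definable preorder of $X$. It remains to choose $S$.

We maintain a partition of $X$, initially with a single part. A choice of
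$S\cap Q$ divides each part into two \emph{pieces}, possibly empty, according
to the parity at $Q$. Suppose that for some unused class $Q$ there is a choice
which divides some part into two pieces of size at least $4s$ each. Then we fix
this choice, declare $Q$ used, and replace this one part by its pieces. We
repeat this for as long as possible. All parts keep size at least $4s$, so we
end with at most $h/(4s)$ parts and at most $h/(4s)$ used classes. The union
$Z_0$ of the used classes has size at most $h/4$. Vertices in different parts
will have different signatures.

Now choose $S\setminus Z_0$ uniformly at random. Call $x$ \emph{safe} if, for
some unused $Q$, it lies with probability at least $1/4$ in a piece of size
less than $4s$. Suppose that $x,x'$ are in the same part and $M_x,M_{x'}$
differ on an unused class $Q$. With probability $1/2$ they are in different
pieces, and one of the two pieces always has size less than $4s$. So one of
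$x,x'$ is safe.

It follows that the vectors of the unsafe vertices of one part agree outside
$Z_0$. The vectors of all unsafe vertices therefore span a space of dimension
at most $h/(4s)+|Z_0|\le h/2$. By linear independence, at least $h/2$ vertices
are safe. Thus, for some $S$, at least $h/8$ vertices lie in a piece of size
less than $4s$. The signature of each of them is shared by fewer than $4s$
vertices, and we take them as $X'$. \qed

\end{proof}

The second difficulty is that we can count only independent sets, while the
difference of two neighborhoods is merely a set of large rank. We will extract
an independent set from it by taking the coloops of a random sample. As in
\cite{ValiantV86}, we try a geometric sequence of sampling rates, and the next
lemma shows that a constant number of rates is enough.

\begin{lemma} \label{lem:coloops}

Let $d\ge2$, and let $U\subseteq V$ satisfy $\kappa(U)\ge d$ and $|U|\le
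d^{13}$. Give each vertex a uniformly random value in $[0,1]$, independently,
and let $S_i$ be the set of vertices of value at most $d^{-i/4}$. Then, with
probability $1-O(d^{-1/4})$, there is an $i\in\{0,\ldots,56\}$ such that $U\cap
S_i$ has at least $d^{1/4}/2$ coloops.

\end{lemma}

\begin{proof}

Delete the elements of $U$ in order of decreasing value, and stop as soon as
the remaining set has at least $\sqrt d$ coloops. If $k$ elements remain and we
have not stopped, then the next deletion decreases the rank with probability
less than $\sqrt d/k$. The expected total decrease is therefore at most $\sqrt
d\,(1+13\ln d)$. If we never stop, the decrease is at least $d$. By Markov's
inequality this happens with probability $O(d^{-1/2}\ln d)$.

Suppose that we stop, and let $\theta$ be the value of the last deleted
element, or 1 if nothing was deleted. Conditioned on the deleted elements and
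their values, the remaining values are independent and uniform in $[0,\theta]$.
Let $i\ge0$ be least with $d^{-i/4}\le\theta$. Almost surely $U\cap S_i$
contains no deleted element, and it contains each remaining element
independently with probability at least $d^{-1/4}$. By Chebyshev's inequality
it keeps at least $d^{1/4}/2$ of the coloops, except with probability at most
$4d^{-1/4}$. Finally, $i\le56$ unless some element of $U$ has value below
$d^{-14}$, which has probability at most $1/d$. \qed

\end{proof}

The sets obtained in this way belong to pairs of vertices, while we need to
order single vertices. To pass from one to the other we use an observation from
the theory of arc colorings \cite{HarnerE72}: if consecutive arcs of a digraph
have different labels, then adjacent vertices have different sets of outgoing
labels.

\begin{lemma} \label{lem:ties}

There is a constant $d_0\ge12$ such that the following holds for all integers
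$d\ge d_0$. Let $X$ be an independent set with pairwise distances at least $d$,
which has a definable preorder with classes of size at most $d^3$. Then some
subset of $X$ of size at least $|X|/2$ has a definable linear order.

\end{lemma}

\begin{proof}

Let $m=|X|$. There are at most $md^3/2$ tied pairs. We will refine the preorder
until at most $m/2$ remain, and then delete one vertex from each of them.

Say that a vertex \emph{separates} $x$ and $x'$ if it lies in $N(x)\oplus
N(x')$. Build a set $J$ greedily, each time adding a vertex which separates at
least $d^6$ tied pairs not separated by the previous ones. In the end $|J|\le
m/(2d^3)$. Choose $J'\subseteq J$ and $X'\subseteq X$ such that $A[X',J']$ is a
nonsingular submatrix of $A[X,J]$ of maximum size. The columns of $J'$ span
those of $J$, so $J'$ and $J$ separate the same pairs of $X$.

The preorder has at least $m/d^3$ classes. By taking one vertex from each of
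$|X'|$ classes we get an independent set of size $|X'|$ with a definable linear
order. Lemma~\ref{lem:link} maps the vertices of $X'$ to distinct subsets of
this set, so we can order $X'$. The vertices of $J'$ have distinct
neighborhoods in $X'$, so we can order $J'$. We now refine the preorder of $X$
by comparing neighborhoods in $J'$. Let $\mathcal P$ be the set of pairs which
are still tied. Every vertex of $G$ separates fewer than $d^6$ pairs of
$\mathcal P$.

For each $\{x,x'\}\in\mathcal P$ choose an independent subset of $N(x)\oplus
N(x')$ of size $d$. Let $Y$ be the union of these sets, and let
$U_{xx'}=(N(x)\oplus N(x'))\cap Y$. Each $U_{xx'}$ has rank at least $d$, and
the sum of their sizes is at most $d^6|Y|\le d^7|\mathcal P|\le md^{10}/2$. So
all but at most $m/4$ pairs of $\mathcal P$ satisfy $|U_{xx'}|\le d^{13}$. Call
the pairs which satisfy this inequality \emph{good}.

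A \emph{round} consists of choosing sets $S_0,\ldots,S_{56}$ as in
Lemma~\ref{lem:coloops} and, independently, a uniformly random set $S\subseteq
V$. For an ordered tied pair $(x,x')$, let $C_i(x,x')$ be the set of coloops of
$U_{xx'}\cap S_i$ which lie in $N(x)$. We perform 100 independent rounds. The
\emph{label} $\lambda(x,x')$ is the sequence of the numbers $|C_i(x,x')\cap S|$
over all $i$ and all rounds. Let
$$ \out(x)=\{\lambda(x,x')\ |\ \{x,x'\}\in\mathcal P\}. $$
A label is a sequence of constant length whose entries are sizes of definable
independent sets. By Lemma~\ref{lem:eq} we can compare labels
lexicographically. We can therefore refine the preorder once more, placing $x$
before a tied vertex $x'$ if the least label of $\out(x)\oplus\out(x')$ belongs
to $\out(x)$.

Suppose that a good pair $\{x,x'\}$ remains tied, that is, $\out(x)=\out(x')$.
Then there are a vertex $y$ tied with $x'$ and a vertex $y'$ tied with $x$ such
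that
\begin{equation} \label{eq:labels}
\lambda(x,x')=\lambda(x',y) \quad\text{and}\quad \lambda(x',x)=\lambda(x,y').
\end{equation}
Fix one of the at most $d^6$ choices of $y,y'$, and consider a single round. By
Lemma~\ref{lem:coloops}, with probability $1-O(d^{-1/4})$ there is an $i$ for
which one of $C_i(x,x')$ and $C_i(x',x)$ has size at least $d^{1/4}/4$.
Condition on $S_0,\ldots,S_{56}$, and by symmetry assume that it is the first.
This set is disjoint from $N(x')$, and hence from $C_i(x',y)$. The size of a
random subset of a $k$-element set takes any given value with probability at
most $k^{-1/2}$. So $S$ meets these two sets in the same number of vertices
with probability at most $2d^{-1/8}$.

If $d_0$ is large enough, the entries of one round thus satisfy
(\ref{eq:labels}) with probability at most $d^{-1/10}$, and those of all rounds
with probability at most $d^{-10}$. The expected number of good pairs which
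remain tied is at most $(md^3/2)\cdot d^6\cdot d^{-10}\le m/4$. We fix an
outcome which attains this bound and use its sets as parameters. \qed

\end{proof}

We are now ready to put the two cases together.

\begin{theorem} \label{thm:main}

There exist a constant $c>0$ and a \cmso\ formula $\alpha(x,y,z)$ with set
parameters such that the following holds. For every graph $G$ of rank-width $r$
and every integer $1\le m\le cr$, there are distinct vertices
$v_0,\ldots,v_{m-1}$ and values of the parameters for which $\alpha$ defines in
$G$ the relation $\{(v_i,v_j,v_{i+j})\ |\ i+j<m\}$.

\end{theorem}

\begin{proof}

By taking $c$ small we may assume that $r$ is large. Let $d$ be the least
positive integer such that there is no independent set of $h$ vertices with
pairwise distances greater than $d$. It exists, because distances are at most
$t$. By Lemma~\ref{lem:few}, some independent set $Z$ of size $h$ has a
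definable preorder with classes of size at most $3d^2$.

If $d<d_0$, we keep one vertex from each class and obtain a linear order on at
least $h/(3d_0^2)$ vertices. Otherwise, the minimality of $d$ gives an
independent set $X$ of size $h$ with pairwise distances at least $d$. By
Lemma~\ref{lem:move}, at least $h/8$ of its vertices have a definable preorder
with classes of size at most $12d^2\le d^3$. By Lemma~\ref{lem:ties}, at least
$h/16$ of them have a definable linear order.

In both cases we have ordered an independent set of size $\Omega(h)=\Omega(r)$.
Let $v_0,\ldots,v_{m-1}$ be its first $m$ vertices. Then $i+j=k$ holds iff
$j\le k$ and the sets $\{v_0,\ldots,v_{i-1}\}$ and $\{v_j,\ldots,v_{k-1}\}$
satisfy $eq$. \qed

\end{proof}

\begin{corollary}

There is a \cmso\ formula with set parameters which, in every graph of
rank-width $r$ and for all positive integers $a,b$ with $ab\le cr$, defines the
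$a\times b$ grid on a subset of the vertices.

\end{corollary}

\begin{proof}

Take $m=ab$. Use one parameter to mark the vertices $v_i$ with $i$ divisible by
$a$, and one to mark $v_a$ if $b>1$. Join $v_i$ to $v_{i+a}$, and also to
$v_{i+1}$ unless $a$ divides $i+1$. \qed

\end{proof}

Both statements are optimal up to the value of $c$. There are graphs with $n$
vertices and rank-width $\Omega(n)$ \cite{LeeLO12}, and a structure defined in
such a graph has at most $n$ elements. Allowing a constant number of copies of
each vertex, as is usual for transductions, changes only the constant.

\section{Lower Bounds}

In this Section we turn Theorem~\ref{thm:main} into lower bounds for model
checking. We call a graph class $\mathcal G$ \emph{tractable} if, for every
\cmso\ sentence $\phi$ on colored graphs, there is a polynomial-time algorithm
which decides $\phi$ on all colorings of graphs of $\mathcal G$. The algorithm
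and the polynomial may depend on $\phi$. Thus, if a class is not tractable, its
model checking problem is not fixed-parameter tractable, and not even in XP.

A language belongs to the linear-time hierarchy iff it is definable in MSO
logic on words with addition on the positions \cite{Wrathall78,MoreO97}. An
example is 3-SAT, with variables named in binary: we guess which occurrences of
literals are true, and use addition to compare names. For a language
$L\subseteq\{0,1\}^*$, let $s_L(m)$ be the size of the smallest Boolean circuit
which decides $L$ on words of length $m$.

\begin{theorem} \label{thm:lower}

Let $\mathcal G$ be a tractable class and $L$ a language of the linear-time
hierarchy. Then there is a constant $k$ such that $s_L(\lfloor cr\rfloor)\le
n^k$ whenever $\mathcal G$ contains a graph with $n$ vertices and rank-width
$r\ge1/c$.

\end{theorem}

\begin{proof}

Take a sentence which defines $L$ on words with addition. Replace addition by
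$\alpha$, restrict all quantifiers to a new color, and treat the letter
predicate and the parameters of $\alpha$ as further colors. The resulting
sentence $\phi$ depends only on $L$.

Given $G\in\mathcal G$, apply Theorem~\ref{thm:main} with $m=\lfloor cr\rfloor$
and fix all colors except the letter predicate accordingly. For a word
$w\in\{0,1\}^m$, give this last color to the vertices $v_i$ with $w_i=1$. The
colored graph satisfies $\phi$ iff $w\in L$. The algorithm for $\phi$ yields a
circuit of size $n^{O(1)}$. After we hard-wire $G$ and the fixed colors, its
only inputs are the bits of $w$. \qed

\end{proof}

\begin{corollary} \label{cor:lower}

Let $\mathcal G$ be a tractable class and $\epsilon>0$. The $n$-vertex graphs
of $\mathcal G$ have rank-width

\begin{enumerate}

\item $O(\log n)$, if some language $L$ of the linear-time hierarchy has
$s_L(m)\ge2^{\epsilon m}$ for all large $m$;

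\item $O(\log n\log\log n)$, if $s_{\text{3-SAT}}(m)\ge2^{\epsilon m/\log m}$
for all large $m$;

\item $O(\log^{1/\epsilon}n)$, if $s_{\text{3-SAT}}(m)\ge2^{m^\epsilon}$ for
all large $m$.

\end{enumerate}

\end{corollary}

The second assumption is a non-uniform version of the exponential time
hypothesis, since after sparsification \cite{ImpagliazzoPZ01} a formula with
$k$ variables takes $O(k\log k)$ bits. Some assumption is needed, because if
P=NP then every class is tractable. We ask for hardness at all large lengths
because $\mathcal G$ may have large rank-width only for very few values of $n$.
The results of \cite{Kreutzer12,KreutzerT10,GanianHLORS14} mentioned in the
Introduction deal with this by imposing a density condition on the class.

Let us now show that the logarithmic bound cannot be lowered.

\begin{theorem}

There is a tractable class which contains arbitrarily large graphs and whose
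$n$-vertex graphs have rank-width $\Theta(\log n)$.

\end{theorem}

\begin{proof}

For every large $m$, take a graph with $m$ vertices and rank-width $\Omega(m)$
\cite{LeeLO12} and add $2^m$ isolated vertices. To decide a sentence with $q$
quantifiers we first discard most isolated vertices, using the threshold
argument of \cite{Lampis09} and taking care to preserve parities.

Let $b_0=2$ and $b_{i+1}=2b_i+2$. Call two numbers $i$-equivalent if they are
equal, or if both are at least $b_i$ and they have the same parity. If $a$ and
$a'$ are distinct and $(i+1)$-equivalent, then every way of writing $a$ as a
sum of two numbers can be matched by writing $a'$ as a sum of two
$i$-equivalent numbers. Indeed, we copy a summand which is below $b_i$, and if
there is none we replace the first summand by $b_i$ or $b_i+1$.

By induction on $q$, treating vertex variables as singleton colors, the truth
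of the sentence is preserved if the number of isolated vertices with each
combination of colors is replaced by a $q$-equivalent number. So we can reduce
the graph to $m+O(1)$ vertices, and exhaustive search then takes time
$2^{O(m)}=n^{O(1)}$. \qed

\end{proof}

\section{Conclusions and Open Problems}

We have shown that rank-width $r$ guarantees a \cmso-definable grid with
$\Theta(r)$ vertices, and in general no more. Under a circuit lower bound for
the linear-time hierarchy, this makes $\Theta(\log n)$ the largest rank-width
that a tractable class can have. The proof avoids looking for a grid as a
vertex-minor, and instead orders an independent set on which the logic can
already count.

Our results do not prove the conjecture stated by Kreutzer in \cite[Section
9]{Kreutzer12}, which says that MSO model checking is not fixed-parameter
tractable on hereditary classes of poly-logarithmically unbounded cliquewidth.
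That conjecture allows neither colors nor parity, and cliquewidth can be
exponentially larger than rank-width. Removing the colors seems to us a
particularly interesting next step. Can a word of length $r^{\Omega(1)}$ always
be encoded in an induced subgraph of a graph of rank-width $r$, in such a way
that a fixed sentence can read it without parameters?

A second question concerns uniformity. Our reduction receives the parameters of
Theorem~\ref{thm:main} as advice. An efficient algorithm for finding them would
allow the assumptions of Corollary~\ref{cor:lower} to be replaced by uniform
ones, for classes whose members can be constructed efficiently.

\end{document}
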